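\documentclass[11pt,a4paper]{amsart}

\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{notation}{Notation}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\inv}{^{-1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sp}{\Sigma^{+}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\Char}{Char}

\title[$\mu$-constant Deformations of Non-isolated Singularities]
{Topological Triviality of $\mu$-constant \\ Deformations of Non-isolated Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Parusi\'nski proved that a family $F=f(x)+tg(x)$ with $|\p_tF|\ll|\p F|$ is topologically trivial. Over $\C$ we extend this to families with arbitrary holomorphic dependence on any number of parameters. The critical locus may have any dimension, provided that it has codimension at least four outside a hypersurface section common to all members of the family. The inequality is then also necessary for a trivialization fixing the critical locus. After adding a quadratic form in two new variables no proviso is needed. Over $\R$ we show that linearity in $t$ cannot be dropped.
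\end{abstract}
\maketitle

Let $F:(\C^n\times\C^m,0)\to(\C,0)$, $F(0,t)\equiv0$, be a holomorphic deformation $F_t(x)=F(x,t)$ of a singular germ $F_0\not\equiv0$. Put $X=F\inv(0)$ and $\Sigma=\{\p_xF=0\}$, and let $\Sigma_0\subset\C^n$ be the critical locus of $F_0$. Set
\[
\mu(F_t,x)=(-1)^{n-1}(\chi(M_{t,x})-1),
\]
where $M_{t,x}$ is the Milnor fibre of $F_t-F_t(x)$ at $x$. At an isolated critical point this is the Milnor number. A \emph{trivialization} of $F$ is a germ of homeomorphism $(x,t)\mapsto(h_t(x),t)$ with $h_0=\mathrm{id}$ and $F_t\circ h_t=F_0$. We prove the following.

\begin{thm}\label{main}
Consider these conditions in a neighbourhood of the origin:
\begin{enumerate}
\item[(i)] $|\p_tF|\ll|\p F|$ as $(x,t)\to\Sigma$;
\item[(ii)] for every $x$, the number $\mu(F_t,x)$ does not depend on $t$;
\item[(iii)] $F$ has a trivialization with $h_t(x)=x$ for all $x\in\Sigma_0$.
\end{enumerate}
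Then {\rm(iii)} $\Rightarrow$ {\rm(ii)} $\Leftrightarrow$ {\rm(i)}. All three are equivalent if $\dim\Sigma_0\le n-4$ and, more generally, under the following hypothesis.
\begin{enumerate}
\item[(H)] There is a holomorphic germ $g(x,t)$, possibly a unit, such that the set $Y=X\cap g\inv(0)$ is a product $Y_0\times\C^m$, and $\Sigma_0\setminus Y_0$ is empty or of dimension at most $n-4$.
\end{enumerate}
\end{thm}

Parusi\'nski \cite{Pa} proved that (i) implies topological triviality for $F=f(x)+tg(x)$, over $\R$ or $\C$. He imposes the inequality along $\{F=\p_tF=0\}$. This is the same condition: the inequality at the origin puts $\Sigma$ inside that set, and at the other points of the set it holds automatically. For his families (i) implies (H), with the given $g$ and with $\Sigma_0\subset Y_0$. So theorem \ref{main} contains the complex case of his theorem. Moreover, for every $F$, condition (i) is equivalent to (iii) for $F+z_1z_2$, see corollary \ref{stable}.

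The method also allows the critical locus to move. A stratification of $\Sigma$ satisfies Thom's condition $a_F$ if $|dF(p)v|\ll|\p F(p)|$ as $p\to z$, for every stratum $S$, every $z\in S$ and every $v\in T_zS$.

\begin{thm}\label{strat}
Suppose that $\dim\Sigma_0\le n-4$, and that $\Sigma$ has a complex analytic Whitney stratification which satisfies $a_F$ and on whose strata $t$ is a submersion. Then $F$ has a trivialization that preserves the strata and is smooth off $\Sigma$.
\end{thm}

In contrast to Thom's isotopy lemmas, Whitney's condition (b) is not required of $X\setminus\Sigma$ along $\Sigma$.

For isolated singularities, $\mu$-constant families are topologically trivial by L\^e--Ramanujam, Timourian and King \cite{LR,Ti,Ki} if $n\ne3$, and by the recent preprint \cite{OA} if $n=3$. For non-isolated singularities with $\dim\Sigma_0\le n-4$, Massey \cite{Ma} showed that constant L\^e numbers at the origin give a constant Milnor fibration. Fern\'andez de Bobadilla showed that they need not give a constant topological type \cite{Bo1}, but that they give topological triviality when $\dim\Sigma_0=1$ and $n\ge5$ \cite{Bo2}. The latter result is the closest to ours. It is confined to critical curves, for which it allows more general deformations than theorem \ref{strat} does. For critical loci of any dimension, Joi\c ta, Stockinger and Tib\u ar \cite{JST} derive from a condition weaker than (i) the constancy of the fibration in a fixed ball, but not topological triviality.

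One would like (i) alone to imply topological triviality. Over $\R$ this is false, as we show in section \ref{Real}. Over $\C$ we do not know whether (H) can be removed. What is left open concerns components of $\Sigma_0$ of codimension two or three, and a positive answer would contain the theorem of \cite{OA}, which we do not use.

We start from Kuo's vector field \cite{Kuo}. It is continuous, but its trajectories may run into $\Sigma$. In section \ref{Disp} we use the h-cobordism theorem, following the idea of \cite{LR}, to push compact sets away from a stratum. In section \ref{Corr} we combine infinitely many such pushes, in the spirit of Bing's shrinking arguments. The main point is that, at each stage, the number of pushes met by one trajectory is bounded independently of their size. The two theorems are deduced in section \ref{Triv}.

\begin{notation}
$\p F$, $\p_xF$, $\p_tF$ are gradients, conjugated in the complex case, so that $dF(\p_xF)=|\p_xF|^2$. We write $a\ll b$ as $p\to Z$ if, for each $\eps>0$, the inequality $a\le\eps b$ holds near every point of $Z$. The letter $U$ stands for a small neighbourhood of $0\in\C^{n+m}$. Simply connected spaces are connected.

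We use the \emph{relative h-cobordism theorem} \cite{Sm} in this form. Let $N$ be a compact smooth cobordism of dimension at least $6$ between manifolds with boundary $N_-$ and $N_+$, with a product structure on the rest of $\p N$. If $N$, $N_-$, $N_+$ are simply connected and $H_*(N,N_-)=0$, then the product structure extends over $N$.
\end{notation}

\section{Displacement in Normal Slices}\label{Disp}

In this section we work near a point $z\in\Sigma$. We assume that, near $z$, the set $\Sigma\subset X$ equals $\{dF=0\}$, has codimension at least $4$ in $\C^{n+m}$, and has a Whitney stratification satisfying $a_F$ on whose strata $t$ is a submersion.

Choose holomorphic coordinates $(y,u)\in\C^k\times\C^l$ at $z$ in which the stratum of $z$ is $\{y=0\}$ and $t$ is a function of $u$. By $a_F$ and Whitney's condition (a), on a small product neighbourhood $u$ is a submersion on every stratum and
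\begin{equation}\label{nonchar}
|\p_uF|\le|\p_yF|.
\end{equation}
We call such a neighbourhood a \emph{normal chart}. In it, $(F,u)$ is a submersion off $\Sigma$. Let $X^u,\Sigma^u\subset\C^k$ denote the slices of $X,\Sigma$ over $u$. Then $\Sigma^u$ has codimension at least $4$, and in particular $k\ge4$. We write $B_\rho=\{|y|\le\rho\}$ and $S_\rho=\p B_\rho$.

\begin{lem}\label{slice}
Fix $u_0$. For every sufficiently small $\eps>0$ there is a neighbourhood of $u_0$ whose points $u$ have the following property. For each compact $K\subset X^u\setminus\Sigma^u$ there is a smooth vector field on $X^u\setminus\Sigma^u$, with compact support in $\{|y|<\eps\}$, whose time-one map moves $K$ off $B_{\eps/2}$.
\end{lem}

\begin{proof}
We shall use twice a standard consequence of triangulation: the zero set of a continuous subanalytic function $\psi\ge0$ on a compact subanalytic set is a deformation retract of $\{\psi\le\kappa\}$, and of $\{\psi<\kappa\}$, for small $\kappa>0$.

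\emph{Step 1.} Take $\eps$ so small that the spheres $S_\rho$, $0<\rho\le\eps$, are transverse to $X^{u_0}\setminus\Sigma^{u_0}$ and to the slices over $u_0$ of all strata. There is $c>0$ such that, for $u$ near $u_0$ and $\eps/2\le\rho\le\eps$, the levels of $F(\cdot,u)$ are transverse to $S_\rho$ at all points of $\{|F|\le c\}\setminus\Sigma^u$. Otherwise points of tangency would converge to some $p\in X^{u_0}$, necessarily in $\Sigma^{u_0}$. By $a_F$ and \eqref{nonchar}, a limit of the tangent spaces to the levels contains the tangent space to the slice of the stratum of $p$. That slice would then be tangent to the sphere, which is excluded.

Consider the tube $T^u=\{y\in B_\rho:|F(y,u)|\le c\}$. By Ehresmann's theorem for manifolds with corners, the pairs $(T^u,T^u\cap S_\rho)$ are diffeomorphic for $u$ near $u_0$. By the same theorem $F$ fibres each pair over the punctured disc, so the pair deformation retracts onto arbitrarily thin tubes. Hence
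\[
X^u\cap B_\rho\simeq X^{u_0}\cap B_\rho,\qquad X^u\cap S_\rho\simeq X^{u_0}\cap S_\rho .
\]
The first space is contractible by the conic structure. The second is simply connected, because the link of any hypersurface germ in $\C^k$ is $(k-3)$-connected, see \cite[Theorem 5.2]{Mi} and \cite{Ha}. Finally, by Thom's first isotopy lemma, $\Sigma^u\cap B_\rho$ is homeomorphic to the cone $\Sigma^{u_0}\cap B_\rho$, so it is contractible.

\emph{Step 2.} Fix $u$ and a Whitney stratification of $X^u$ in which $\Sigma^u$ is a union of strata. Choose $\rho\in(\eps/2,\eps)$ with $S_\rho$ transverse to these strata. Put $A=X^u\cap B_\rho$ and $\p A=X^u\cap S_\rho$. We claim that \emph{if an open subset $O$ of $A$ or of $\p A$ is simply connected, then so is $O\setminus\Sigma^u$.}

Remove the strata of $\Sigma^u$ in order of increasing dimension, so that each is closed in what remains. A point of such a stratum has a basis of neighbourhoods $D\times\mathrm{cone}(L)$. Here $D$ is a disc or a half-disc in the stratum, and $L$ is the link of a hypersurface germ in a normal slice of dimension at least $4$. As $L$ is simply connected, these neighbourhoods remain simply connected when the stratum is deleted. So the deletion preserves connectedness, and every covering of the complement extends over the stratum. The claim follows.

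\emph{Step 3.} The function $\psi=|\p_yF|^2$ on $A$ vanishes exactly on $\Sigma^u\cap B_\rho$. Take $\kappa>0$ so small that $\psi>\kappa$ on $K\cap A$, that $\{\psi\le\kappa\}$ and $\{\psi<2\kappa\}$ are contractible, and that $\psi$ has no critical value in $(0,2\kappa]$ on $A\setminus\Sigma^u$ or on $\p A\setminus\Sigma^u$. Then $N=\{\psi\ge\kappa\}$ is a compact manifold with corners of dimension $2k-2\ge6$. Its faces are $N_-=\{\psi=\kappa\}$ and $N_+=N\cap\p A$. We have
\[
N\simeq A\setminus\Sigma^u,\qquad N_+\simeq\p A\setminus\Sigma^u,\qquad N_-\simeq\{\psi<2\kappa\}\setminus\Sigma^u ,
\]
so all three are simply connected by steps 1 and 2. By excision,
\[
H_*(N,N_-)=H_*(A,\{\psi\le\kappa\})=0 .
\]
Regard a collar of $N_-\cap N_+$ in $N_+$ as the product part of the boundary. The relative h-cobordism theorem gives
\[
N\setminus N_+\cong(N_-\setminus N_+)\times[0,1).
\]
Take the vector field that runs down the second factor and extend it smoothly across $N_-$. Multiply it by a function $\ge0$ with compact support in $A\setminus(\p A\cup\Sigma^u)$, equal to $1$ on the trajectories leading from the compact set $N\cap B_{\eps/2}$ to $N_-$. The resulting flow maps $\{\psi\le\kappa\}$ into itself in positive time, and by time one it carries $(A\cap B_{\eps/2})\setminus\Sigma^u$ into this set, which misses $K$. The opposite field is the one required.
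\end{proof}

Next we treat all slices at once. The covering device in the proof is familiar from the bundle theorem of \cite[Essay II]{KS}.

\begin{prop}\label{push}
Let $Q$ be a compact set of values of $u$ in a normal chart. For each small $\eps>0$ there is $\delta\in(0,\eps)$ with the following property. Let $Q'\subset Q$ be compact, let $Q''$ be an open neighbourhood of $Q'$, and let $K\subset U\setminus\Sigma$ be compact. Then there is a smooth time-dependent vector field $\zeta_\lambda$, $\lambda\in[0,1]$, vanishing for $\lambda$ near $0$ and $1$, such that
\begin{enumerate}
\item[(a)] $\zeta$ has compact support in $\{|y|<\eps,\ u\in Q''\}\setminus\Sigma$;
\item[(b)] $dF(\zeta_\lambda)=0$ and $du(\zeta_\lambda)=0$;
\item[(c)] the time-one map of $\zeta$ moves $K$ off $X\cap\{|y|\le\delta,\ u\in Q'\}$.
\end{enumerate}
\end{prop}

\begin{proof}
By compactness of $Q$, for each $\eps$ there is $\delta(\eps)\in(0,\eps)$ such that the conclusion of lemma \ref{slice} holds for all $u\in Q$, with $B_{\delta(\eps)}$ in place of $B_{\eps/2}$. Put $d=2l$, $\eps_0=\eps$, $\eps_{j+1}=\delta(\eps_j)$ and $\delta=\eps_{d+1}$.

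We define compact sets $K=K_0\subset\dots\subset K_{d+1}$ disjoint from $\Sigma$. Given $K_j$ and $u\in Q'$, take a field on $X^u\setminus\Sigma^u$, supported in $\{|y|<\eps_j\}$, that moves $K_j\cap X^u$ off $B_{\eps_{j+1}}$. Since $(F,u)$ is a submersion off $\Sigma$, it extends to a field satisfying (a), with $\eps_j$ for $\eps$, and (b). The extension moves $K_j$ off $X\cap\{|y|\le\eps_{j+1}\}$ over a whole neighbourhood of $u$. Choose a finite cover $\mathcal U_j$ of $Q'$ by such neighbourhoods. Let $K_{j+1}$ be the union of $K_j$ and the supports of the corresponding fields.

Write $Q'=Q_0\cup\dots\cup Q_d$, where each $Q_j$ is a finite disjoint union of compact sets smaller than the Lebesgue numbers of $\mathcal U_0,\dots,\mathcal U_d$. This is possible since $Q'\subset\R^d$. For each piece of $Q_j$ take the field attached to a member of $\mathcal U_j$ containing it. Multiply these fields by functions of $u$ with disjoint supports, equal to $1$ on the pieces, and add. The time-one map $\theta_j$ of the sum sends $K_j$ into $K_{j+1}$ and off the set $X\cap\{|y|\le\eps_{j+1},\ u\in Q_j\}$. That set is preserved by every $\theta_i$ with $i>j$. Hence $\theta_d\circ\dots\circ\theta_0$ satisfies (c), and we obtain $\zeta$ by running the $d+1$ fields in succession.
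\end{proof}

\section{Correction of a Continuous Vector Field}\label{Corr}

Fix a unit vector $e\in\C^m$ and put $s=\mathrm{Re}\langle t,e\rangle$. Let $\Sp$ be a closed subset of $U$ with $\Sigma\subset\Sp\subset X$. Let $w$ be a continuous real vector field on $U$, smooth off $\Sp$, such that
\begin{equation}\label{lift}
dF(w)=0,\qquad dt(w)=e .
\end{equation}
Its integral curves are parametrized by $s$, which we call time. They need not be unique. We make two assumptions.

\begin{enumerate}
\item[(A)] Through each point of $\Sp$ there passes exactly one germ of integral curve contained in $\Sp$.
\item[(B)] $\Sp$ is a countable union of compact sets, each of one of two types.

\noindent\emph{Type 1.} There is $T>0$ such that an integral curve meeting the set at time $s_0$ lies in $\Sp$ for $|s-s_0|\le T$.

\noindent\emph{Type 2.} The set lies in $\{y=0,\ \sigma(u)=0,\ d\sigma(w)\ne0\}$, for a normal chart in which $\Sp=\Sigma$ and a smooth real function $\sigma$.
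\end{enumerate}

\begin{prop}\label{flow}
Under these assumptions there is a continuous local flow near the origin that preserves $F$, covers the translations $t\mapsto t+se$, preserves $\Sp$, follows the curves of {\rm(A)} on $\Sp$, and is smooth off $\Sp$.
\end{prop}

Let $E\subset U$ be the closed ball of radius $3R$ about $0$. In this section a \emph{curve} is a continuous map $\gamma$ of a compact interval into $E$, parametrized by $s$. For a continuous vector field $v$, the \emph{defect} of $\gamma$ is
\[
\df_v\gamma=\max_{\alpha\le\beta}\Big|\gamma(\beta)-\gamma(\alpha)-\int_\alpha^\beta v(\gamma(s))\,ds\Big| .
\]
It vanishes exactly for integral curves of $v$, which we call $v$-curves. It is subadditive under subdivision of the interval. It is also continuous under uniform convergence, where the intervals converge and the curves are extended by constants. The Arzel\`a--Ascoli theorem gives:
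\begin{equation}\label{cp}
\text{if }\df_v\gamma_i\to0,\text{ then a subsequence of }(\gamma_i)\text{ converges to a $v$-curve.}
\end{equation}

A \emph{correction} is a smooth vector field $\eta$ with compact support in $U\setminus\Sp$ such that $dF(\eta)=0$ and $dt(\eta)=0$. Adding a correction does not change $w$ near $\Sp$, so it preserves \eqref{lift}, (A) and (B).

\begin{lem}\label{avoid}
Let $v$ be the sum of $w$ and a correction. Let $K\subset(E\setminus\Sp)\cap\{s=a\}$ be compact, let $b>a$, and suppose that the $v$-curves issuing from $K$ avoid $\p E$ up to time $b$. Then for each $c>0$ there is a correction $\eta$, supported in $\{a<s<b,\ \dist(\cdot,\Sp)<c\}$, such that
\begin{enumerate}
\item[(1)] $\df_v\gamma\le c$ for every $(v+\eta)$-curve $\gamma$;
\item[(2)] the $(v+\eta)$-curves issuing from $K$ avoid $\Sp\cup\p E$ up to time $b$.
\end{enumerate}
\end{lem}

\begin{proof}
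Fix $v$. Call a compact set $Z\subset\Sp\cap E$ \emph{sufficient} if the lemma holds for all $K,a,b,c$ such that the $v$-curves from $K$ also avoid $Z$ up to time $b$. The set $\Sp\cap E$ is sufficient, with $\eta=0$. We must show that the empty set is sufficient.

By \eqref{cp} the points reached from $K$ up to time $b$ form a compact set. So the intersection of a chain of sufficient sets is sufficient, and there is a minimal sufficient set $Z$. Suppose $Z\ne\emptyset$. By Baire's theorem some $z\in Z$ has a neighbourhood in $Z$ contained in one of the sets of (B). We shall find an open set $O\ni z$ such that $Z'=Z\setminus O$ is sufficient, contradicting minimality.

The set $O$ is specified below and does not depend on $K,a,b,c$. Suppose that the $v$-curves from $K$ avoid $Z'\cup\p E$ up to time $b$. By \eqref{cp} we may decrease $c$ so that
\begin{equation}\label{robust}
\text{curves from $K$ with }\df_v\le c\text{ avoid }Z'\cup\p E\text{ up to time }b.
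\end{equation}
Put $\Delta=(b-a)/N$ and $s_i=a+i\Delta$. We define $\eta$ on the slabs $s_i\le s\le s_{i+1}$ in chronological order, taking it to be zero where it is not yet defined. We shall check that (1) holds at every stage, so that \eqref{robust} always applies. When we come to the $i$-th slab, the curves from $K$ have so far avoided $\Sp$ and have arrived at a compact set $K_i\subset\{s=s_i\}\setminus\Sp$.

\smallskip
\emph{Type 1.} Choose $O$ so that $Z\cap O$ lies in the given set, and take $\Delta<T$. The $v$-curves from $K_i$ cannot meet $Z\cap O$ by time $s_{i+1}$, since they start outside $\Sp$. They avoid $Z'\cup\p E$ by \eqref{robust}. As $Z$ is sufficient, we can apply the lemma to $K_i$ on $[s_i,s_{i+1}]$ with $c/N$ in place of $c$. Condition (1) follows by subadditivity.

\smallskip
\emph{Type 2.} Centre the chart at $z$. Multiply $\sigma$ by a constant and choose $r>0$ so that, on $\mathcal O=\{|y|\le4r,\ |u|\le4r\}$,
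\[
d\sigma(v)\ge1,\qquad Z\cap\mathcal O\subset\{y=0,\ \sigma=0\}.
\]
Extend $y,u,\sigma$ from $\mathcal O$ to smooth functions on $U$, and let $M\ge2$ bound their derivatives along $v$ on $E$. Put $O=\{|y|<r,\ |u|<r\}\subset\mathcal O$.

The constants are chosen in the following order. First comes a small $\eps<r$, to be fixed at the end. Proposition \ref{push}, with $Q=\{|u|\le2r\}$, gives $\delta$. Then we take $N$ with $M\Delta<\delta$. Finally, using \eqref{cp}, we take $0<c'\le c/2N$ so small that, along any curve with $\df_v\le c'$, the increments of $y,u,\sigma$ differ from the integrals of $dy(v),du(v),d\sigma(v)$ by at most $\Delta/N$. Define subsets of $\mathcal O$ by
\begin{align*}
C&=X\cap\{|y|\le\delta,\ |u|\le2r,\ |\sigma|\le M\Delta\},\\
D&=\{|y|<\eps,\ |u|<3r,\ |\sigma|<2M\Delta\}.
\end{align*}
Since $F$ is constant on $v$-curves, a $v$-curve that reaches $Z\cap O$ within time $\Delta$ starts in $C$.

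Proposition \ref{push} gives a field $\zeta_\lambda$, supported in $D\setminus\Sp$, that moves $K_i$ off $C$. On $s_i\le s\le s_i+h$, where $0<h<\Delta$, put $\eta=h\inv\zeta_{(s-s_i)/h}$. We call this a \emph{push}. In the time $\lambda=(s-s_i)/h$, the equation of motion reads $\gamma'=hv(\gamma)+\zeta_\lambda(\gamma)$. As $h\to0$ its solutions from $K_i$ converge uniformly to those of $\zeta$. So for small $h$ they avoid $\Sp$ and end in a compact set $K_i'$ disjoint from $C$. Together with \eqref{robust}, this shows that the $v$-curves from $K_i'$ avoid $Z\cup\p E$ up to time $s_{i+1}$. We define $\eta$ on $[s_i+h,s_{i+1}]$ by the sufficiency of $Z$, with $c'$ in place of $c$.

It remains to check (1). Let $\gamma$ be any $(v+\eta)$-curve, at any stage. Pushes annihilate $du$ and $d\sigma$. So on every time interval the increments of $u$ and $\sigma$ along $\gamma$ differ from the integrals of $du(v)$ and $d\sigma(v)$ by at most $\Delta$. The same is true of $y$ on intervals during which $\gamma$ is outside $D$.

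Put $T_0=r/2M$ and suppose that $\gamma(\alpha)\in D$. During $[\alpha,\alpha+T_0]$ we then have $|u|\le3r+r/2+\Delta<4r$ and $|y|\le\eps+r/2+\Delta<4r$. Thus $\gamma$ stays in $\mathcal O$, and
\[
\sigma(\gamma(\beta))\ge-2M\Delta+(\beta-\alpha)-\Delta\qquad\text{for }\alpha\le\beta\le\alpha+T_0 .
\]
Hence $\gamma(\beta)\notin D$ if $(4M+1)\Delta\le\beta-\alpha\le T_0$. It follows that $\gamma$ meets the supports of at most
\[
\nu=(4M+3)\big(1+(b-a)/T_0\big)
\]
pushes. This number does not depend on $\eps$ or $\Delta$.

During one push, between the first and the last moment at which $\gamma$ is in $\overline D$, the coordinate $y$ changes by at most $2\eps$ and $u$ by at most $Mh<\eps$. Before and after these moments $\gamma$ follows $v$. The same applies to every subinterval. So the defect of $\gamma$ during one push is at most $M'\eps$, where $M'$ depends only on $v$ and the chart. Therefore
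\[
\df_v\gamma\le\nu M'\eps+Nc'\le c
\]
if $\eps$ is small enough. For small $\eps$, the set $D$ also lies within distance $c$ of $\Sp$. Thus $Z'$ is sufficient.
\end{proof}

\begin{proof}[Proof of proposition \ref{flow}]
Choose $c_0,\tau>0$ with $c_0+2\tau\max_E|w|<R$. A curve with $\df_w<c_0$ then moves by less than $R$ during $[-\tau,\tau]$. Consider the compact sets
\[
\{p:\ |p|\le2R,\ s(p)=a,\ \dist(p,\Sp)\ge1/q\},\qquad a\in\mathbb Q\cap(-\tau,\tau),\quad q=1,2,\dots
\]
List them as $K_1,K_2,\dots$, each occurring twice, once for each direction of time. Lemma \ref{avoid} holds for both directions, since our assumptions are symmetric.

Starting from $v_0=w$, we use the lemma to construct $v_j=v_{j-1}+\eta_j$ such that:
\begin{enumerate}
\item[(a)] the $v_j$-curves from $K_j$, in the chosen direction, avoid $\Sp\cup\p E$ up to time $\pm\tau$;
\item[(b)] the support of $\eta_j$ is within distance $1/j$ of $\Sp$, and misses the compact sets swept out in (a) by $K_1,\dots,K_{j-1}$;
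\item[(c)] every $v_j$-curve $\gamma$ satisfies $\df_{v_i}\gamma<2^{-i}c_0$ for $0\le i\le j$.
\end{enumerate}
Condition (c) for $v_{j-1}$ guarantees the hypothesis of the lemma. If $c$ in the lemma is small enough, then (b) holds, and (c) is inherited by \eqref{cp} and the continuity of the defect.

By (b), the fields $v_j$ stabilize on compact subsets of $U\setminus\Sp$ to a smooth field $v_\infty$ satisfying \eqref{lift}. Let $|p|<2R$ and $|s(p)|<\tau$. If $p\notin\Sp$, the trajectory $\gamma_p$ of $v_\infty$ through $p$ meets one of the listed sets. So it exists on $[-\tau,\tau]$ and avoids $\Sp$. If $p\in\Sp$, let $\gamma_p:[-\tau,\tau]\to\Sp$ be the curve given by (A). In both cases $\gamma_p$ is a $v_j$-curve for all large $j$. Hence
\begin{equation}\label{alldef}
\df_{v_i}\gamma_p\le2^{-i}c_0\qquad\text{for all }i,
\end{equation}
and the curves $\gamma_p$ are equicontinuous.

Off $\Sp$ they depend smoothly on $p$. Let $p_j\to p\in\Sp$ with $|p|<R$, and let $\gamma$ be the limit of a subsequence of $(\gamma_{p_j})$. If $\gamma$ were not contained in $\Sp$, it would pass through some $p'\notin\Sp$ with $|p'|<2R$ and $|s(p')|<\tau$. By smooth dependence it would equal $\gamma_{p'}$ and miss $\Sp$, which is absurd. So $\gamma$ lies in $\Sp$, where all the $v_i$ equal $w$. Now \eqref{alldef} gives $\df_w\gamma=0$, and (A) gives $\gamma=\gamma_p$. Thus the curves $\gamma_p$ form a continuous local flow.
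\end{proof}

\section{Topological Triviality}\label{Triv}

It is enough to find, for each vector $e$ of a real orthonormal basis $e_1,\dots,e_{2m}$ of $\C^m$, a field $w$ as in section \ref{Corr}. Indeed, for $t=\sum s_je_j$ we then define $(h_t(x),t)$ by applying to $(x,0)$ the flows of proposition \ref{flow} in succession, for the times $s_1,\dots,s_{2m}$. Flowing back in the reverse order gives a continuous inverse.

\begin{proof}[Proof of theorem \ref{strat}]
Apply $a_F$ at the origin to lifts of the vectors $\p/\p t_j$. This gives $|\p_tF|\le C|\p_xF|$, so $\Sigma=\{dF=0\}\subset X$. Since $t$ is a submersion on the strata, $\Sigma$ has codimension at least $4$. So there is a normal chart at each of its points. We take $\Sp=\Sigma$.

A complex Whitney stratification satisfies Verdier's condition (w) \cite{Te}. Add $U\setminus\Sigma$ as a stratum. By \cite[4.6]{Ve}, $e$ lifts to a vector field $\xi$ on $U$ that is tangent to the strata, smooth on each of them, and rugose: near any point of a stratum $S$,
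\begin{equation}\label{rug}
|\xi(q)-\xi(p)|\le C|q-p|\qquad(p\in S,\ q\in U).
\end{equation}
We may take $\xi$ real analytic on each stratum. Indeed, Verdier's construction extends a rugose lift from one skeleton to the next. At each step Whitney's approximation theorem lets us replace the lift on the new strata by an analytic one, with an error smaller than the distance to the previous skeleton. This preserves \eqref{rug}.

Define the Kuo field
\begin{equation}\label{kuo}
w=\xi-\frac{dF(\xi)}{|\p_xF|^2}\,\p_xF\quad\text{off }\Sigma,\qquad w=\xi\quad\text{on }\Sigma .
\end{equation}
It satisfies \eqref{lift}, and it is continuous by $a_F$. By \eqref{rug} and Gronwall's inequality, an integral curve in $\Sigma$ through a point of $S$ coincides locally with the trajectory of $\xi|_S$. This is (A).

For (B) we use the existence of stratifications with the strict Thom condition \cite{HMS}. It says that $\Sigma$ is a locally finite union of complex submanifolds $A$ such that, near each point of $A$,
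\begin{equation}\label{strict}
|dF(q)v|\le C|q-p|\,|v|\,|\p F(q)|\qquad(p\in A,\ v\in T_pA,\ q\in U).
\end{equation}
The field $\xi$ need not be tangent to them. Cover each $A\cap S$ by countably many normal charts for $S$, in each of which $A\cap S=\{y=0,\ \varphi(u)=0\}$ with $\varphi$ real analytic. Let $z$ be a point of this set, and consider the derivatives $\xi^j\varphi$ of $\varphi$ along $\xi|_S$.

Suppose that $\xi^j\varphi(z)\ne0$ for some $j$, and take the least such $j$. With $\sigma=\xi^{j-1}\varphi$, the point $z$ lies in $\{y=0,\ \sigma=0,\ d\sigma(w)\neq0\}$. This set is a countable union of compact sets of type 2.

The points at which all $\xi^j\varphi$ vanish form a closed subset of the chart, and we claim that its compact subsets are of type 1. For $z$ in such a subset, the trajectory $\gamma_0$ of $\xi|_S$ through $z$ stays in the chart for a uniform time $T$ in both directions. By analyticity it stays in $A$. So $\xi(p)\in T_pA$ for $p\in\gamma_0$, and \eqref{rug}--\eqref{strict} give $|w(q)-w(p)|\le C|q-p|$ for all nearby $q\in U$. By Gronwall's inequality every integral curve of $w$ through $z$ coincides with $\gamma_0$ during that time. This proves (B), and the theorem follows.
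\end{proof}

For theorem \ref{main} we need three known results.

\begin{enumerate}
\item[(F1)] Let $f$ be a nonconstant holomorphic function on a domain in $\C^N$. View the blow-up of its Jacobian ideal inside the projectivized cotangent bundle. Then the exceptional divisor is, as a cycle and up to sign, the projectivized characteristic cycle of the constructible function $\mu(f,\cdot)$. In particular each of its components is the conormal variety of its image. See \cite[\S2]{PP}.
\item[(F2)] The generic L\^e numbers of $f$ at $x$ are the Segre numbers of the Jacobian ideal. They are obtained by cutting the divisor of (F1) with generic hyperplanes, pushing down, and taking multiplicities at $x$. If $F(x,t)=0$ for all $t$ and these numbers for $F_t$ at $x$ do not depend on $t$, then $|\p_tF|\ll|\p F|$ along $\{x\}\times\C^m$. This is Massey's extension of the L\^e--Saito theorem, see \cite[Chapter 6]{Ma} and \cite[\S\S2, 5]{GG}.
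\item[(F3)] Let $P$ be a perverse sheaf with characteristic variety $\Char P=\bigcup T^*_{Z_i}$, let $f$ be holomorphic, and let $j$ be the inclusion of $\{f\ne0\}$. Then $\Char(j_!j^*P)$ is the union, over those $Z_i\not\subset f\inv(0)$, of $T^*_{Z_i}$ and of the part over $f\inv(0)$ of the relative conormal space of $f|_{Z_i}$. See \cite[3.4.2]{BMM} and \cite{Gi}.
\end{enumerate}

\begin{proof}[Proof of theorem \ref{main}]
\emph{{\rm(i)} and {\rm(H)} imply {\rm(iii)}.} Call a covector \emph{horizontal} if it annihilates all $\p/\p t_j$. By (i), $\Sigma=\{dF=0\}\subset X$, and the divisor of (F1) for $F$ consists of horizontal covectors. So the images of its components are tangent to all $\p/\p t_j$, and are products $Z_i\times\C^m$. In particular
\begin{equation}\label{product}
\Sigma=\Sigma_0\times\C^m .
\end{equation}
Take a Whitney stratification of $\Sigma_0$ in which each $Z_i$ is a union of strata. By (F1) and Whitney's condition (a), its product with $\C^m$ satisfies $a_F$.

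Let $w_0$ be the field \eqref{kuo} for the constant lift $\xi=e$. If $Y=\emptyset$, the proof of theorem \ref{strat} with this lift gives (iii). So assume that $0\in Y$, and put $\Sp=\Sigma\cup Y$. As $F$ vanishes on $Y_0\times\C^m$, we have $w_0=e$ on all of $\Sp$. We modify $w_0$ so that $g$ serves as a control function along $Y$. The gluing is that of \cite{Pa}, while the estimate that comes from linearity there is replaced by an argument in the manner of \cite{BMM}.

By (F3), applied to the constant sheaf and to $F$, the variety $\Char\C_X$ lies in the relative conormal space of $F$. So over $Y$ it is horizontal. The variety $\Char\C_Y$ is horizontal because $Y$ is a product. The exact sequence
\[
0\to\C_{X\setminus Y}\to\C_X\to\C_Y\to0
\]
shows that $\Char\C_{X\setminus Y}$ is horizontal over $Y$. Since $X$ is a hypersurface, a shift of $\C_X$ is perverse, and we may apply (F3) to it and to $g$. We conclude that \emph{every limit, at a point of $Y$, of covectors $\alpha\,dF+\beta\,dg$ taken at points of $X\setminus\Sp$ is horizontal.}

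By the curve selection lemma, $dF$ and $dg$ are independent on $X\setminus\Sp$ near the origin. By the statement just proved, so are $\p_xF$ and $\p_xg$, and the shortest lift $w_1$ of $e$ that annihilates $dF$ and $dg$ tends to $e$ as the point tends to $Y$ within $X\setminus\Sp$. Choose an open neighbourhood $V_1$ of $X\setminus\Sp$ in $U\setminus\Sp$, so thin that $w_1$ is defined and smooth on $V_1$ and still tends to $e$ at $Y$.

Next, $|dg(e)|<C|g|$ on $\Sigma\setminus Y$ for some $C$. To see this, normalize a component of $\Sigma$ not contained in $Y$. The normalization and the zero set of $g$ on it are products with $\C^m$. At a generic point of that zero set, $g$ is therefore a unit times a function independent of $t$. So $g\inv\p g/\p t_j$ is holomorphic off a set of codimension two, hence everywhere.

It follows that the open set
\[
V_0=\{p\in U\setminus Y:\ F(p)\ne0\ \text{ or }\ |dg(w_0)(p)|<C|g(p)|\}
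\]
contains $\Sigma\setminus Y$, and that $V_0\cup V_1=U\setminus Y$. With a subordinate partition of unity put $w=\rho_0w_0+\rho_1w_1$, and put $w=e$ on $Y$. This field is continuous, is smooth off $\Sp$, and satisfies \eqref{lift}. It equals $e$ on $\Sp$, which gives (A). On $X$ we have $|dg(w)|\le C|g|$, so an integral curve that meets $Y$ lies in $Y$. Thus the compact subsets of $Y$ are of type 1. Near $\Sigma\setminus Y$ we have $w=w_0$, and normal charts exist there by (H). The proof of theorem \ref{strat} therefore gives (B) on $\Sigma\setminus Y$. We obtain a trivialization that fixes $\Sigma_0\cup Y_0$ pointwise.

\smallskip
\emph{{\rm(iii)} implies {\rm(ii)}.} The number $\mu$ is invariant under topological right equivalence, so $\mu(F_t,h_t(x))=\mu(F_0,x)$. This proves (ii) at points of $\Sigma_0$. Any other point is $h_t(x')$ with $x'\notin\Sigma_0$, and there both $\mu(F_t,\cdot)$ and $\mu(F_0,\cdot)$ vanish.

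\smallskip
\emph{{\rm(ii)} implies {\rm(i)}.} By (F1), the exceptional divisor for $F_t$ does not depend on $t$. So the critical locus of $F_t$ is $\Sigma_0$, and $F_t=F_t(0)=0$ on it. The generic L\^e numbers at each $x\in\Sigma_0$ are constant, and (F2) gives (i).

\smallskip
\emph{{\rm(i)} implies {\rm(ii)}.} The family $\widetilde F=F+z_1z_2$ of germs on $\C^{n+2}$ satisfies (i). Let $g(x)$ be an equation of the union of the $(n-1)$-dimensional components of $\Sigma_0$, with $g=1$ if there are none. By \eqref{product}, whose proof did not use (H), $F$ vanishes on $\{g=0\}$. So $\{\widetilde F=g=0\}=\{z_1z_2=g=0\}$ is a product with $\C^m$. The other components of $\Sigma_0\times\{0\}$ have codimension at least $4$ in $\C^{n+2}$. Hence $\widetilde F$ satisfies (H), and therefore (iii) and (ii). By the Thom--Sebastiani theorem $\mu(\widetilde F_t,(x,0))=\mu(F_t,x)$, so $F$ satisfies (ii).
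\end{proof}

\begin{cor}\label{stable}
With no assumption on the critical locus, $F$ satisfies {\rm(i)} if and only if $F(x,t)+z_1z_2$ has a trivialization that fixes $\Sigma_0\times\{0\}$ pointwise.
\end{cor}

\begin{proof}
The trivialization was obtained in the last paragraph. Conversely, it implies (i) for $F+z_1z_2$, and we restrict this inequality to $z_1=z_2=0$.
\end{proof}

\section{A Counterexample over the Reals}\label{Real}

King \cite{Ki} found real families without coalescing of critical points that are not topologically trivial. The next result shows that the inequality (i) does not help. The use of an antipodal symmetry in its proof is borrowed from Looijenga \cite{Lo}.

\begin{thm}
There is a polynomial $F:\R^6\times\R\to\R$, with $F(0,t)\equiv0$, such that $\p_xF$ vanishes only at the origin,
\[
|\p_tF|\le C|t|\,|\p_xF|,
\]
and $F$ is not topologically trivial.
\end{thm}

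\begin{proof}
By \cite{Ke} there is a compact contractible smooth $5$-manifold $N$ whose boundary is a homology sphere with nontrivial fundamental group. The double of $N$ is a homotopy $5$-sphere, so it is diffeomorphic to $S^5$. Form the connected sum of the standard pair $(S^5,S^4)$ with two copies of $(S^5,\p N)$, symmetrically at two antipodal points. We get a connected hypersurface $L\subset S^5$ with $\pi_1(L)\ne1$. Its two sides are contractible and are exchanged by the antipodal map. So $L$ is the regular zero set of an odd smooth function. Approximate this function in the $C^1$ topology by an odd polynomial, and make the polynomial homogeneous using powers of $|x|^2$. We obtain a form $P$ of odd degree $d$, with $\p P\ne0$ off the origin, whose zero set on $S^5$ is isotopic to $L$.

For large $R$, the star-shaped set $\{|x|\le R,\ |P|\le1\}$ is a cobordism between its faces $P=\pm1$. These faces are diffeomorphic to the two sides of $L$, and $P$ is a submersion on the rest of the boundary. By the relative h-cobordism theorem we can alter $P$ in the interior of this set to get a smooth function $G_0:\R^6\to\R$ without critical points. Choose a polynomial $G_1$ with $|\p G_1-\p G_0|<\frac12|\p G_0|$ on $\{|x|\le3R\}$, and put
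\[
G=G_1-G_1(0)+\lambda P,\qquad\lambda=(|x|^2/4R^2)^q .
\]
Euler's identity gives, for $x\ne0$,
\begin{equation}\label{euler}
\langle\p(\lambda P),\p P\rangle=\lambda\big(|\p P|^2+2qd\,P^2/|x|^2\big)\ge\lambda|\p P|^2 .
\end{equation}

For large $q$ the polynomial $G$ has no critical points. On $\{|x|\le R\}$ this is because $\lambda P\to0$ in $C^1$. On $\{R\le|x|\le3R\}$ we have $\langle\p G_1,\p P\rangle>0$, and on $\{|x|\ge3R\}$ we have $\lambda|\p P|>|\p G_1|$. In both of these regions \eqref{euler} gives $\langle\p G,\p P\rangle>0$. Moreover, for large $q$ the leading form of $G$ is $\lambda P$, and by \eqref{euler} its gradient vanishes only at $0$.

Let $\widetilde G(x,x_0)$ be the homogenization of $G$. We have shown that $\p_x\widetilde G$ vanishes only at the origin of $\R^7$. By homogeneity $|\p\widetilde G/\p x_0|\le C'|\p_x\widetilde G|$. So $F(x,t)=\widetilde G(x,t^2)$ satisfies the stated inequality, and $F(0,t)\equiv0$ since $G(0)=0$. For $t\ne0$ the set $F_t\inv(0)$ is a smooth manifold. The set $F_0\inv(0)$ is a cone over $L$, and it is not a topological manifold at its vertex because $\pi_1(L)\ne1$. Hence $F$ has no trivialization.
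\end{proof}

\end{document}
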